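# Low-energy spectrum of the supersymmetric SYK model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the low-energy spectrum of the $\mathcal N=2$ supersymmetric Sachdev–Ye–Kitaev model, with $N$ fermions and a supercharge of odd degree $p$, is that of the super-Schwarzian theory when $N^{7/16}\ll p\ll N^{1/2}$. The result covers the cosine law for the number of ground states of each charge, the gap above them, and the density of excited states. The first two statements hold already for $p\gg N^{2/5}$. For every large fixed $p$ we also determine the ground state entropy per fermion up to an error $p^{-9/4}$.

The proof follows the route by which Corwin and Knizel reached the open KPZ stationary measure: from a matrix product algebra to an Askey–Wilson measure with atoms, and then to the edge of that measure as $q\to1$. Here the algebra holds only approximately, and we need a comparison that remains accurate on exponentially small scales.

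## 1 Introduction

The *$\mathcal N=2$ supersymmetric Sachdev–Ye–Kitaev* (SYK) model [12] is a random Hamiltonian on the exterior algebra $\Lambda=\bigoplus_k\Lambda^k$ of $\mathbb C^N$. Let $c_1^*,\dots,c_N^*$ be the fermionic creation operators and let $p$ be odd. For $I=\{i_1<\dots<i_p\}$ put $\Psi_I=c_{i_1}^*\cdots c_{i_p}^*$. The supercharge and the Hamiltonian are
$$
Q=\mu^{-1/2}\sum_{|I|=p}\xi_I\Psi_I,\qquad H=QQ^*+Q^*Q,\qquad \mu=\binom{(N+p)/2}{p},
$$
where the $\xi_I$ are independent complex Gaussians with $\mathbb E|\xi_I|^2=1$.

Since $p$ is odd, $Q^2=0$. Let $H_k$ be the restriction of $H$ to $\Lambda^k$. Its kernel, the space of *BPS states*, is isomorphic to the cohomology of $Q$ in degree $k$. The dimension $h_k$ of this kernel is almost surely equal to its minimum over all $p$-forms. Thus $h_k$ is a deterministic invariant of a generic form.

Our goal is to describe the bottom of the spectrum of $H_k$. The simplest consequence of our main result is that, for $N^{7/16}\ll p\ll N^{1/2}$,
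$$
\dim\ker H=\Big(\frac4\pi+o(1)\Big)\Big(2\cos\frac{\pi}{2p}\Big)^N .
$$

Fu, Gaiotto, Maldacena and Sachdev [12] argued that the low-energy physics of $H$ is governed by the $\mathcal N=2$ super-Schwarzian theory, and that the ground state entropy per fermion is $\log(2\cos\frac\pi{2p})$. The spectrum of that theory was computed in [21, 18]; see also [16]. It has ground states only in a window of $p$ consecutive degrees, with a cosine profile, and a gap above them. The same spectrum underlies the predicted mass gap of near-BPS black holes [5].

Confinement of the BPS states to this window is the *R-charge concentration* conjecture of [8]. In algebra the question goes back to Moreno-Socías and Snellman [19], who studied the Hilbert series of $\Lambda/(Q)$ for generic $Q$. Lundqvist and Nicklasson [17] proved a lower bound for this series and disproved one of the original conjectures.

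The work closest to ours is in physics. Berkooz, Brukner, Narovlansky and Raz [4] and Boruch, Lin and Yan [6] computed the moments of $H$ as $N\to\infty$ with $p^2/N$ fixed, and recovered the super-Schwarzian spectrum by afterwards sending $p^2/N\to0$. Convergence of moments does not control the joint limit, because the relevant states form a fraction of about $\exp(-\pi^2N/8p^2)$ of the spectrum.

For the model without supersymmetry there are rigorous results on the global density [11], the free energy at fixed temperature [13, 14], and the leading order of the spectral edge [2, 14]. The bosonic Schwarzian measure was constructed in [3]. We know of no earlier proof of the super-Schwarzian predictions for $p\ll\sqrt N$.

### 1.1 The Witten index

Throughout we write
$$
\lambda=\frac{2p^2}{N},\qquad q=e^{-\lambda},\qquad j=j(k)=\frac{k-N/2}{p},\qquad \mathcal Z=\frac2p\Big(2\cos\frac\pi{2p}\Big)^N .
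$$
We call $j$ the *charge*.

**Assumption 1.1.** Limits are taken along a sequence of pairs $(N,p)$ with $p$ odd, $p/N^{1/2}\to0$ and $p/N^{2/5}\to\infty$. Equivalently, $\lambda\to0$ and $\lambda^2p\to\infty$.

Under this assumption $\mathcal Z=\frac2p2^Ne^{-\pi^2/4\lambda+o(1)}$. Taking Euler characteristics gives, uniformly in $k$,
$$
\sum_{m\in\mathbb Z}(-1)^mh_{k+mp}=\sum_{m\in\mathbb Z}(-1)^m\binom N{k+mp}=\frac1p\sum_{\omega^p=-1}\omega^{-k}(1+\omega)^N=(\cos\pi j+o(1))\,\mathcal Z. \tag{1.1}
$$
The roots $e^{\pm i\pi/p}$ give the main term. The others are negligible because $\cos x\le e^{-x^2/2}$ for $|x|\le\pi/2$.

### 1.2 The super-Schwarzian spectral measure

For $j\in\mathbb R$ define an infinite measure on $[0,\infty)$ by
$$
\varrho_j(dE)=\mathbf 1_{|j|<1/2}\cos(\pi j)\,\delta_0(dE)+\sum_{x=1/2\pm j}\frac{\sinh\big(\pi\sqrt{E-x^2}\big)}{2\pi E}\,\mathbf 1_{E>x^2}\,dE .
$$
Up to the unit of energy, this is the measure found in [21, 18]. Its continuous part starts at $\gamma_j^2$, where $\gamma_j=\big||j|-\frac12\big|$.

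### 1.3 Statement of the main result

**Theorem 1.2.** *In parts (1)–(4) suppose that Assumption 1.1 holds, and fix $\varepsilon\in(0,\frac12)$.*

1. **Concentration of charge:** *Uniformly in $k$, we have $h_k=(\cos\pi j+o(1))\mathcal Z$ if $|j|\le\frac12-\varepsilon$, and $h_k=o(\mathcal Z)$ if $|j|\ge\frac12+\varepsilon$.*

2. **Gap:** *Suppose that $j$ stays bounded and $\gamma_j\ge\varepsilon$. For large $N$, the expected number of eigenvalues of $H_k$ in $(0,\lambda^2(\gamma_j-\varepsilon)^2]$ is at most $\mathcal Z\exp(-c\varepsilon^2p^3/N)$, where $c>0$ is an absolute constant.*

3. **Super-Schwarzian law:** *If $p/N^{7/16}\to\infty$ and $j(k)\to j_\infty\in\mathbb R$, then for every $E>0$*
$$
\mathcal Z^{-1}\,\#\{\text{eigenvalues of }H_k\text{ in }[0,\lambda^2E]\}\longrightarrow\varrho_{j_\infty}([0,E])\quad\text{in }L^1(\mathbb P).
$$

4. **Number of BPS states:** *If $p/N^{7/16}\to\infty$, then $h_k=(\mathbf 1_{|j|<1/2}\cos\pi j+o(1))\mathcal Z$ uniformly in $k$, and $\sum_kh_k=(\frac4\pi+o(1))(2\cos\frac\pi{2p})^N$.*

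5. **Entropy at fixed degree:** *There is $p_0$ such that for all odd $p\ge p_0$ and all $N\ge p^{9/4}$,*
$$
0\le\frac1N\log\sum_kh_k-\log\Big(2\cos\frac\pi{2p}\Big)\le p^{-9/4}.
$$

Since $\log(2\cos\frac\pi{2p})=\log2-\frac{\pi^2}{8p^2}+O(p^{-4})$, part (5) confirms the entropy formula of [12] to its first nontrivial order in $1/p$. It applies in particular when $N\to\infty$ with $p$ fixed.

The theorem does not settle the predictions in full. Parts (1) and (2) count states, and do not exclude a vanishing proportion of exceptional ones. Moreover, the physics literature predicts a version of (1)–(4) for smaller $p$, including fixed $p$. That remains open, and we do not expect the exponents $2/5$ and $7/16$ to be thresholds.

#### Outline

Section 2 explains the ideas of the proof. Section 3 derives the approximate algebra, and Section 4 uses it to prove parts (1) and (2). Section 5 introduces the Askey–Wilson model. Section 6 deduces parts (3)–(5) from a comparison with that model, Proposition 6.1, which is proved in Section 7. The $q\to1$ asymptotics are proved in Section 8.

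#### Notation

We write $(a;q)_\infty=\prod_{n\ge0}(1-aq^n)$. For operators, $O(\cdot)$ refers to the operator norm. Constants $c,C>0$ may change from line to line. They are absolute in Proposition 4.1. Elsewhere they may depend on a bound for $|j|$ and on the parameter $\tau$ of Section 5.

## 2 Key ideas in proving Theorem 1.2

### 2.1 Key ideas in proving Theorem 1.2 (1)–(2)

On the Wiener chaos of the couplings, $Q$ splits as $A+B^*$, where $A$ lowers the order of the chaos and $B^*$ raises it. These are two anticommuting differentials. On low chaoses each is exact and has nearly constant nonzero singular values, $\alpha$ and $\beta$ respectively. To show this we isolate the top eigenvalue of a one-particle operator, an idea used by Basu, Kothari and Midha [2] for the ordinary SYK model.

When $\alpha>\beta$, the homological perturbation lemma [10] shows that $Q$ is exact too, with gap $\alpha-\beta$. The equation $\alpha=\beta$ locates the edge of the window. A weighted estimate in the style of Agmon [1] turns this into a count of eigenvalues, and the index (1.1) supplies the cosine.

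### 2.2 Key ideas in proving Theorem 1.2 (3)–(5)

Corwin and Knizel [9], building on [7], start from a $q$-deformed matrix product algebra whose spectral measures are Askey–Wilson measures. They let $q\to1$ and magnify a window of size $(1-q)^2$ at the edge. After renormalization they obtain an infinite measure with a density and finitely many atoms.

We apply the same scheme to the algebra generated by $A$ and $B$. The limiting infinite measure is $\varrho_j$, and its atom counts BPS states.

The new difficulty is that our relations have errors which are only polynomially small in $\lambda$, while the window has mass of order $e^{-\pi^2/4\lambda}$ up to a power of $\lambda$. We show that the resolvent of $H$ is dominated, block by block, by the resolvent of a single Askey–Wilson Jacobi matrix. Each error is then multiplied by the same exponentially small factor as the main term.

## 3 A matrix product algebra for the supercharge

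Fix $k$. Let $\mathcal H$ be the space of random linear maps $X:\Lambda^k\to\Lambda$, with inner product $\langle X,Y\rangle=\binom Nk^{-1}\mathbb E\operatorname{tr}X^*Y$. Operators on $\Lambda$ act on $\mathcal H$ from the left. If $\Omega$ is the inclusion map, then
$$
\langle\Omega,F(H)\Omega\rangle=\tbinom Nk^{-1}\,\mathbb E\operatorname{tr}F(H_k).
$$
Let $\mathcal H_{\ell,d}$ be the subspace of maps with values in $\Lambda^d$ whose entries lie in the $\ell$-th Wiener chaos. We call $\ell$ the *level* and $d$ the *degree*.

Multiplication by $\xi_I$ equals $a_I+b_I^*$, where $a_I,b_I$ are independent bosonic annihilation operators. Hence
$$
Q=A+B^*,\qquad A=\mu^{-1/2}\sum_Ia_I\Psi_I,\qquad B^*=\mu^{-1/2}\sum_Ib_I^*\Psi_I .
$$
Since the $\Psi_I$ anticommute,
$$
A^2=B^2=0,\qquad AB^*+B^*A=0. \tag{3.1}
$$
Put $\alpha_d^2=\binom{d+p}p/\mu$, $\beta_d^2=\binom{N-d}p/\mu$ and $\eta_\ell=(\ell+1)\lambda/p$. Let $x=j(d)+\frac12$. For $|x|\le10/\lambda$, expanding the logarithms of the $p$ factors gives
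$$
\log\alpha_d^2=\lambda x+O\big((1+x^2)\lambda^2/p\big),\qquad \log\beta_d^2=-\lambda x+O\big((1+x^2)\lambda^2/p\big). \tag{3.2}
$$

The *particle–hole symmetry* $c_i\leftrightarrow c_i^*$ maps $\Lambda^d$ to $\Lambda^{N-d}$ and maps $Q^*$ to an operator with the law of $Q$. It exchanges the roles of $A$ and $B$.

**Lemma 3.1.** *Let $|j(d)|\le8/\lambda$. On $\mathcal H_{\ell,d}$,*
$$
\frac{BB^*}{\beta_d^2}+\frac{B^*B}{\beta_{d-p}^2}=1+O(\eta_\ell),\qquad \frac{AA^*}{\alpha_{d-p}^2}+\frac{A^*A}{\alpha_d^2}=1+O(\eta_\ell).
$$
*Moreover, for every deterministic $\xi$, the norm of $Q$ on $\Lambda^d$ is at most $C(\lambda/p)^{1/2}\|\xi\|_2$.*

*Proof.* By symmetry it suffices to treat $B$. On $(\Lambda^p)^*\otimes\Lambda^d$ define
$$
T=\mu^{-1}\sum_{I,J}|J\rangle\langle I|\otimes\Psi_I^*\Psi_J .
$$
For $v\in\Lambda^{d-p}$ let $Vv=\mu^{-1/2}\sum_J|J\rangle\otimes\Psi_Jv$. Then $BB^*=\beta_d^2+d\Gamma(T)$ and $B^*B=d\Gamma(VV^*)$, where $d\Gamma(T)$ is the sum of the actions of $T$ on each $b$-quantum. On level $\ell$ we have $\|d\Gamma(T)\|\le\ell\|T\|$.

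We have $V^*V=\beta_{d-p}^2$. Also $TV=-\beta_d^2V$, because $\Psi_J\Psi_I=-\Psi_I\Psi_J$. Therefore $T+\beta_d^2\beta_{d-p}^{-2}VV^*$ vanishes on the range of $V$. It remains to show that $T=O(p/N)$ on the orthogonal complement of this range.

The operator $T$ is self-adjoint and commutes with $U(N)$. By Pieri's rule, $(\Lambda^p)^*\otimes\Lambda^d$ is a sum of distinct irreducible representations $W_0,\dots,W_p$. Here $W_0$ is the range of $V$, and $\dim W_r=n_r-n_{r-1}$ with $n_r=\binom Nr\binom N{d-p+r}$. Since $n_r/n_{r-1}\ge N/2r\ge2$, we have $\dim W_r\ge Nn_0/4$ for $r\ge1$.

Let $t_r$ be the eigenvalue of $T$ on $W_r$. Use $\operatorname{tr}T^2=\binom Nd\alpha_d^2\beta_d^2$ and $\binom Nd/n_0=\beta_{d-p}^2/\alpha_{d-p}^2$ to get
$$
\sum_{r\ge1}t_r^2\dim W_r=n_0\beta_d^4\Big(\frac{\alpha_d^2\beta_{d-p}^2}{\alpha_{d-p}^2\beta_d^2}-1\Big)\le C\lambda n_0 .
$$
Thus $|t_r|\le C\sqrt{\lambda/N}\le C\lambda/p$ for $r\ge1$, as required.

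Finally, $t_0<0$, so $T\le C\lambda/p$. The last claim follows from $\|Qv\|^2=\langle\bar\xi\otimes v,T(\bar\xi\otimes v)\rangle$. ∎

Let $\hat A$ and $\hat B$ be the partial isometries in the polar decompositions of $A$ and $B$.

**Corollary 3.2.** *Let $|j(d)|\le6/\lambda$ and $\eta_\ell\le c$. On $\mathcal H_{\ell,d}$ we have $A=\alpha_d\hat A+O(\eta_\ell)$, $B^*=\beta_d\hat B^*+O(\eta_\ell)$, and*
$$
\hat A^2=\hat B^2=0,\qquad \hat A\hat A^*+\hat A^*\hat A=\hat B\hat B^*+\hat B^*\hat B=1. \tag{3.3}
$$
*If $j(d)$ is bounded, then also*
$$
\hat A\hat B^*=-q\hat B^*\hat A+O(\eta_\ell),\qquad \hat B\hat A^*=-q\hat A^*\hat B+O(\eta_\ell). \tag{3.4}
$$

*Proof.* The ranges of $BB^*$ and $B^*B$ are orthogonal by (3.1). By Lemma 3.1 they span $\mathcal H_{\ell,d}$, and the nonzero eigenvalues of $BB^*$ are $\beta_d^2(1+O(\eta_\ell))$. The same argument applies to $A$. For (3.4), substitute into $AB^*+B^*A=0$. By (3.2), $\alpha_d\beta_{d+p}/(\alpha_{d+p}\beta_d)=q+O(\lambda^2/p)$. ∎

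## 4 Proof of Theorem 1.2 (1)–(2)

**Proposition 4.1.** *Let $0<\varepsilon\le1$, and suppose that $x=j(k)-\frac12$ lies in $[\varepsilon,4/\lambda]$. Let $\mathcal V\subset\Lambda^k$ be the intersection of $\ker Q$ with the spectral subspace of $H_k$ for $[0,\lambda^2(x-\varepsilon)^2]$. Then*
$$
\mathbb E\dim\mathcal V\le4\tbinom Nk\exp(-c\varepsilon^2\lambda p).
$$

*Proof.* We may assume that $\varepsilon^2\lambda p$ is large, since otherwise the bound is trivial. Put $L=\lfloor c_0\varepsilon p\rfloor$ with $c_0$ small.

**Step 1.** We claim that every $v\in\mathcal H$ of degree $k$ supported on levels at most $L$ satisfies
$$
\lambda(x-\varepsilon/4)\|v\|\le\|Qv\|+\|Q^*v\|. \tag{4.1}
$$
Let $\sigma$ be the Moore–Penrose inverse of $A$. It raises the level by one, so $G=\sigma(1+B^*\sigma)^{-1}=(1+\sigma B^*)^{-1}\sigma$ makes sense level by level. By (3.1),
$$
(1+\sigma B^*)Q\sigma+\sigma Q(1+B^*\sigma)=(1+\sigma B^*)(1+B^*\sigma)+(A\sigma+\sigma A-1).
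$$
By (3.3), the last bracket vanishes on levels at most $L$ in degree $k$. Multiplying by the two inverses, which do not lower the level, gives
$$
\|v\|^2=\langle Q^*v,Gv\rangle+\langle v,GQv\rangle .
$$
Only levels at most $L+1$ enter here. On those levels, the geometric series bounds the norm of $G$ by $(\alpha_d-\beta_d-C\eta_{L+2})^{-1}$, with $d=k-p$ in the first term and $d=k$ in the second. By (3.2) we have $\alpha_d-\beta_d\ge\lambda x-C/p$ in both cases. For $c_0$ small this proves (4.1).

**Step 2.** Let $\mathcal K\subset\mathcal H$ consist of the maps with range in $\mathcal V$. Then $\binom Nk^{-1}\mathbb E\dim\mathcal V$ is the squared norm of the projection of $\Omega$ onto $\mathcal K$.

Put $\theta=c_1\varepsilon\lambda$, $\delta=e^{-\theta L}$ and $s=\lambda(x-\varepsilon)$. Let $w$ act on level $\ell$ as multiplication by $w_\ell=(e^{-\theta\ell}-\delta)_+$. Let $a$ be the supremum of $\|wX\|$ over unit vectors $X\in\mathcal K$.

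For such $X$ we have $QX=0$, $HX\in\mathcal K$ and $\|HX\|\le s^2$. Moreover $|w_\ell-w_{\ell'}|\le C\theta(w_\ell+\delta)$ when $|\ell-\ell'|\le2$. Hence $\|QwX\|=\|[Q,w]X\|\le C\theta(a+\delta)$. Writing $X_\ell$ for the level components of $X$, we also have
$$
\|Q^*wX\|^2\le\langle wX,HwX\rangle=\operatorname{Re}\langle wX,wHX\rangle-\tfrac12\sum_{\ell,\ell'}(w_\ell-w_{\ell'})^2\langle X_\ell,HX_{\ell'}\rangle\le s^2a^2+C\theta^2(a+\delta)^2 .
$$
Apply (4.1) to $wX$ and take the supremum. This gives $\frac34\varepsilon\lambda a\le C\theta(a+\delta)$, so $a\le\delta/2$ if $c_1$ is small. Since $\delta\le\frac12$, we conclude that $|\langle\Omega,X\rangle|\le a/w_0\le\delta$. ∎

*Proof of Theorem 1.2 (1).* The kernel of $H_k$ is contained in $\mathcal V$. By Proposition 4.1 and particle–hole symmetry, $h_d\le4\binom Nde^{-c\varepsilon^2\lambda p}$ when $\frac12+\varepsilon\le|j(d)|\le4/\lambda$. For larger $|j(d)|$ we use $h_d\le\binom Nd$. Since $\binom Nd\le C2^NN^{-1/2}e^{-\lambda j(d)^2/2}$, we obtain, uniformly in $k$,
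$$
\sum_{m:\,|j+m|\ge1/2+\varepsilon}h_{k+mp}\le\frac{C2^N}{p}\big(e^{-c\varepsilon^2\lambda p}+e^{-4/\lambda}\big)=o(\mathcal Z). \tag{4.2}
$$
The last step uses $\lambda^2p\to\infty$ and $\pi^2/4<4$. This proves the second claim. If $|j|\le\frac12-\varepsilon$, then (4.2) covers every $m\ne0$, and (1.1) gives the first claim. ∎

*Proof of Theorem 1.2 (2).* The nonzero eigenvalues of $H_k$ are the squares of the nonzero singular values of $Q:\Lambda^d\to\Lambda^{d+p}$, for $d=k$ and $d=k-p$. In both cases $x=j(d)+\frac12$ satisfies $|x|\ge\gamma_j$.

If $x>0$, the corresponding singular vectors in $\Lambda^{d+p}$ lie in $\ker Q$, and Proposition 4.1 applies in degree $d+p$. If $x<0$, apply particle–hole symmetry first. Finally, the binomial coefficients are at most $\mathcal Ze^{C/\lambda}$, and $1/\lambda=o(\lambda p)$. ∎

## 5 The Askey–Wilson model

### 5.1 Definition of the model

We now write down the structure that (3.3) and (3.4) generate from $\Omega$ when the errors are dropped. It is a version of the chord Hilbert space of [4, 6], and Lemma 5.1 is essentially their computation.

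Put $r_m=(1-q^{2m})^{1/2}$. Let $\mathcal H_+^\circ$ and $\mathcal H_-^\circ$ have orthonormal bases $(f_m)_{m\ge0}$ and $(f'_m)_{m\ge0}$. The vectors $f_m,f_m'$ have level $2m+1$. Let $\mathcal H_0^\circ$ be an orthogonal sum of even levels. Level $0$ is spanned by a unit vector $\Omega$. For $m\ge1$, level $2m$ is spanned by unit vectors $u_m,u_m'$ with $\langle u_m,u_m'\rangle=-q^m$.

Define $\hat B^*,\hat A:\mathcal H_0^\circ\to\mathcal H_+^\circ$, and record their adjoints:
$$
\begin{aligned}
&\hat B^*\Omega=f_0,&&\hat B^*u_m=r_mf_m,&&\hat B^*u_m'=0,\\
&\hat A\Omega=0,&&\hat Au_m=f_{m-1},&&\hat Au_m'=-q^mf_{m-1},\\
&\hat Bf_0=\Omega,&&\hat Bf_m=(u_m+q^mu'_m)/r_m,&&\hat A^*f_m=u_{m+1}.
\end{aligned}\tag{5.1}
$$
Define $\hat A^*,\hat B:\mathcal H_0^\circ\to\mathcal H_-^\circ$ by exchanging $\hat A$ with $\hat B$ and primed with unprimed vectors. With $x_\pm=\frac12\pm j$, put
$$
D_+=q^{-x_+/2}\hat A+q^{x_+/2}\hat B^*,\qquad D_-=q^{-x_-/2}\hat B+q^{x_-/2}\hat A^*,\qquad H^\circ=D_+^*D_++D_-^*D_- .
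$$
By (3.2), $D_+$ and $D_-$ imitate $Q$ and $Q^*$ in degree $k$. Let $\mu_j^\circ$ be the spectral measure of $H^\circ$ at $\Omega$.

### 5.2 Its spectral measure

The Askey–Wilson measure with base $q^2$ and all four parameters zero is the law of $\cos\theta$, where $\theta\in[0,\pi]$ has density
$$
\rho(\theta)=\frac{(q^2;q^2)_\infty}{2\pi}\big|(e^{2i\theta};q^2)_\infty\big|^2=\frac2\pi\sin\theta\sum_{n\ge0}(-1)^nq^{n(n+1)}\sin((2n+1)\theta). \tag{5.2}
$$
The second equality is Jacobi's triple product. The Jacobi matrix with zero diagonal and off-diagonal entries $r_1,r_2,\dots$ has as its spectral measure the law of $2\cos\theta$ [15, §14.26]. This law is symmetric.

Put $E_x(\theta)=2\cosh(\lambda x)-2\cos\theta$. Let $\nu_x$ be the image of $q^x\rho(\theta)\,d\theta/E_x(\theta)$ under $E_x$.

**Lemma 5.1.** *We have*
$$
\mu_j^\circ=\nu_{x_+}+\nu_{x_-}+\mathbf 1_{|j|<1/2}\Big(\sum_{n\in\mathbb Z}(-1)^nq^{n^2+2nj}\Big)\delta_0 .
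$$

*Proof.* From (5.1) and $x_++x_-=1$ one finds $D_-D_+^*=0$ and
$$
D_+D_+^*f_m=2\cosh(\lambda x_+)f_m+r_{m+1}f_{m+1}+r_mf_{m-1},\qquad D_+\Omega=q^{x_+/2}f_0 .
$$
The same holds for $D_-$. Hence $\mu_j^\circ$ equals $\nu_{x_+}+\nu_{x_-}$ on $(0,\infty)$.

To find the atom, put $z=q^{|x|}$ and expand $1/E_x(\theta)=\sum_{n\ge0}z^{n+1}\sin((n+1)\theta)/\sin\theta$. By (5.2), $\nu_x$ has mass $q^x\sum_{n\ge0}(-1)^nq^{n(n+1)}z^{2n+1}$. The case $x=0$ follows by monotone convergence.

For $x=\frac12\pm j$, this mass is $-\sum_{n\ge1}(-1)^nq^{n^2\pm2nj}$ if $x\ge0$, and $\sum_{n\ge0}(-1)^nq^{n^2\mp2nj}$ if $x\le0$. Subtracting the two masses from $1$ gives the claim. ∎

On $\mathcal H_0^\circ$, and likewise on $\mathcal H$, put
$$
P=\hat B^*\hat B,\qquad R=\hat A^*\hat A,\qquad S=P+R-1,\qquad Y=\hat A^*\hat B^*+\hat B^*\hat A^* .
$$
In the model, $S\Omega=-\Omega$ and $S(u_n\pm u'_n)=\mp q^n(u_n\pm u_n')$. Also $Y\Omega=u_1+u_1'$ and $Y(u_n\pm u_n')=r_n(u_{n+1}\pm u'_{n+1})$. It follows that $H^\circ=K^\circ+Y+Y^*$, where $K^\circ$ preserves levels, and that on level $2n$
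$$
K^\circ=2+\lambda S+O(\lambda^2),\qquad S^2=q^{2n},\qquad SY=qYS,\qquad Y^*Y=(1-S)(1+qS). \tag{5.3}
$$

At $j=0$ we have exactly $K^\circ=2\cosh\frac\lambda2+2\sinh\frac\lambda2\,S$, so the span of $\Omega$ and the vectors $u_n+u_n'$ is invariant. Consequently $\mu_0^\circ$ is the spectral measure of the Jacobi matrix $\mathsf J=\mathsf D-\mathsf X\ge0$, where $\mathsf D$ is diagonal and $\mathsf X$ is off-diagonal, with entries
$$
\mathsf d_n=2\cosh\tfrac\lambda2-2q^n\sinh\tfrac\lambda2,\qquad \mathsf x_n=\sqrt{(1+q^n)(1-q^{n+1})},\qquad n\ge0 .
$$
Up to an affine map, this is the Askey–Wilson Jacobi matrix with parameters $(q^{-1/2},-q^{1/2},0,0)$. The first parameter exceeds one and produces the atom.

For $\tau>0$ put
$$
M=\lceil1/\lambda\rceil,\qquad \kappa=\frac{\lambda^2M}\tau,\qquad F_\tau(E)=\Big(\frac{\kappa}{\kappa+E}\Big)^M,\qquad \mathfrak m=2\sqrt{\pi/\lambda}\;e^{-\pi^2/4\lambda}.
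$$
By Stirling's formula, $\binom Nk\mathfrak m/\mathcal Z\to1$ when $j$ is bounded. The next lemma is proved in Section 8.

**Lemma 5.2.** *If $\lambda\to0$ and $j\to j_\infty$, then $\mathfrak m^{-1}\int F_\tau\,d\mu_j^\circ\to\int e^{-\tau E}\varrho_{j_\infty}(dE)$.*

## 6 Asymptotics of the trace and proof of Theorem 1.2 (3)–(5)

The main technical input is the following comparison, proved in Section 7.

**Proposition 6.1.** *Suppose that Assumption 1.1 holds, $p/N^{7/16}\to\infty$, and $j$ is bounded. For every $\tau>0$,*
$$
\langle\Omega,F_\tau(H)\Omega\rangle=\int F_\tau\,d\mu_j^\circ+o(\mathfrak m).
$$

*Proof of Theorem 1.2 (3).* Let $\varrho^{(N)}$ be $\mathcal Z^{-1}$ times the expected eigenvalue counting measure of $H_k/\lambda^2$. By Proposition 6.1 and Lemma 5.2,
$$
\int F_\tau(\lambda^2E)\,\varrho^{(N)}(dE)\to\int e^{-\tau E}\varrho_{j_\infty}(dE).
$$
We have $F_\tau(\lambda^2E)\ge e^{-\tau E}$, with convergence uniformly on compact sets. The ratio $F_\tau/F_{\tau/2}$ is decreasing, so for large $N$ the contribution of $E>E_0$ to the left side is at most $Ce^{-\tau E_0/2}$. Thus the Laplace transforms of $\varrho^{(N)}$ converge. By the continuity theorem, $\varrho^{(N)}([0,E])\to\varrho_{j_\infty}([0,E])$ for every $E>0$.

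It remains to remove the expectation. Let $s_1\le s_2\le\cdots$ be the square roots of the eigenvalues of $H_k/\lambda^2$. They are the singular values of $\lambda^{-1}(Q,Q^*)$ on $\Lambda^k$. By the last claim of Lemma 3.1, each $s_i$ is a $C(\lambda p)^{-1/2}$-Lipschitz function of $\xi$. Gaussian concentration gives, for fixed $\delta>0$,
$$
\mathbb E\,\#\{i:|s_i-\mathbb Es_i|>\delta\}\le2\tbinom Nke^{-c\delta^2\lambda p}=o(\mathcal Z).
$$
Up to errors that are $o(\mathcal Z)$ in $L^1$, the count $\#\{s_i\le s\}$ therefore lies between the deterministic counts $\#\{\mathbb Es_i\le s\pm\delta\}$. Taking expectations identifies the limit of the deterministic counts. Letting $\delta\to0$ finishes the proof. ∎

*Proof of Theorem 1.2 (4).* Suppose that $j(k)\to j_\infty$. Letting $E\downarrow0$ in part (3) gives $\limsup h_k/\mathcal Z\le\varrho_{j_\infty}(\{0\})$. Part (1) gives the matching lower bound, and handles unbounded $j$. Since this holds along every sequence, the estimate is uniform.

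By (4.2), the degrees with $|j|>1$ contribute $o(p\mathcal Z)$ to $\sum_kh_k$. The remaining degrees form a Riemann sum for $p\mathcal Z\int_{-1/2}^{1/2}\cos(\pi j)\,dj=\frac2\pi p\mathcal Z$. ∎

*Proof of Theorem 1.2 (5).* For $\omega=e^{i\pi/p}$ we have $\sum_kh_k\omega^k=(1+\omega)^N$. This gives the lower bound.

Put $N_0=\lceil p^{9/4}\rceil$, and note that $\frac7{16}<\frac49<\frac12$. By part (4), for $p$ large and every $n\in[N_0,2N_0)$, a generic $p$-form in $n$ variables has total cohomology of dimension at most $2(2\cos\frac\pi{2p})^n$.

Split the $N$ variables into blocks with sizes in this range, and add up one generic form from each block. By the Künneth formula, the total cohomology of the sum has dimension at most $2^{N/N_0}(2\cos\frac\pi{2p})^N$. A generic form in all $N$ variables has no more cohomology than this one. ∎

## 7 Proof of Proposition 6.1

### 7.1 Lemmas for the comparison

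Let $D=\lceil C_\tau\lambda^{-3/2}\rceil$, with $C_\tau$ large, and let $n_1=15D$. Let $H^\flat$ be the compression of $H$ to degree $k$ and levels $0,2,\dots,2n_1$. Let $H^{\circ\flat}$ be the corresponding compression of $H^\circ$. Both are nonnegative and block tridiagonal, with block index $n$ standing for level $2n$.

The hypothesis $p/N^{7/16}\to\infty$ means that $\lambda^{7/2}p\to\infty$. Since $\mathsf x_n^2\asymp r_{n+1}^2\asymp\min(1,\lambda(n+1))$, it gives
$$
\frac{n+1}p=o(\lambda^2)\,\mathsf x_n^2\quad\text{uniformly for }n\le n_1+2,\qquad\qquad \frac{n_1^2}p=o(1). \tag{7.1}
$$
Below, all levels are at most $2n_1+4$ and all degrees have bounded charge. By Corollary 3.2 and (3.2), $H^\flat=K+X+X^*$, where $K$ preserves the level, $X$ raises it by two, and
$$
K=2+\lambda S+O(\lambda^2),\qquad X=Y+O(\eta_{2n})\quad\text{on level }2n. \tag{7.2}
$$
In particular, $\|H^\flat\|\le7$ and $\|H^{\circ\flat}\|\le7$.

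**Lemma 7.1.** *We have $\langle\Omega,F_\tau(H)\Omega\rangle=\langle\Omega,F_\tau(H^\flat)\Omega\rangle+O(e^{-3/\lambda})$. The same holds for $H^\circ$ and $H^{\circ\flat}$.*

**Lemma 7.2.** *On level $\ell$ of $\mathcal H$, the operators $\hat B^*\hat A^*\hat B^*$ and $\hat A^*\hat B^*\hat A^*$ have norm at most $r_{\lfloor\ell/2\rfloor+1}\big(1+C(\ell+1)/p\big)$.*

**Lemma 7.3.** *There is $C_0$ such that $\mathsf G=\kappa(\mathsf J+\kappa-C_0\lambda^2)^{-1}$ has nonnegative entries, and the $(n,n')$ blocks of*
$$
G=\kappa(H^\flat+\kappa)^{-1}\qquad\text{and}\qquad G^\circ=\kappa(H^{\circ\flat}+\kappa)^{-1}
$$
*have norm at most $(1+C\lambda)\mathsf G_{nn'}$.*

**Lemma 7.4.** *There is a level-preserving linear map $\iota$ from the model to $\mathcal H$, with $\iota\Omega=\Omega$, such that the $(n,n')$ block of $H^\flat\iota-\iota H^{\circ\flat}$ is $O((n+1)/p)$ for $|n-n'|\le1$ and zero otherwise.*

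### 7.2 Proof of Proposition 6.1

By Lemma 7.1, and since $e^{-3/\lambda}=o(\mathfrak m)$, it suffices to compare $\langle\Omega,G^M\Omega\rangle$ with $\langle\Omega,(G^\circ)^M\Omega\rangle$. The resolvent identity gives
$$
G^M\iota-\iota(G^\circ)^M=-\frac1\kappa\sum_{i=0}^{M-1}G^{i+1}\big(H^\flat\iota-\iota H^{\circ\flat}\big)(G^\circ)^{M-i}.
$$
By Lemma 7.4 and (7.1), the block norms of the middle factor are bounded by the entries of $o(\lambda^2)(1+\mathsf X)$. Entrywise,
$$
\mathsf X\mathsf G=(\mathsf D+\kappa-C_0\lambda^2)\mathsf G-\kappa\le4\mathsf G .
$$
Recall that $M/\kappa=\tau/\lambda^2$ and that $(1+C\lambda)^{M+1}$ is bounded. Lemma 7.3 therefore shows that the two quantities differ by $o(1)\,(\mathsf G^{M+1})_{00}$. Finally, by Lemma 5.2 with $j=0$,
$$
(\mathsf G^{M+1})_{00}\le(1-C_0\lambda^2/\kappa)^{-M-1}\int F_\tau\,d\mu_0^\circ=O(\mathfrak m).
$$
This proves the proposition. ∎

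### 7.3 Proofs of the lemmas in Section 7.1

#### 7.3.1 Proof of Lemma 7.1

The function $F_\tau$ is analytic and bounded by $2^M$ inside the ellipse with foci $0,8$ passing through $-\kappa/2$. This ellipse has Bernstein parameter at least $1+c\sqrt\kappa$, and $\kappa\asymp\lambda$. By Bernstein's theorem [22, Theorem 8.2], for $C_\tau$ large there is a polynomial $\Pi$ of degree $D$ with $|F_\tau-\Pi|\le e^{-3/\lambda}$ on $[0,8]$. Chebyshev's extremal inequality then gives $|F_\tau(E)-\Pi(E)|\le3E^D$ for $E>8$.

The spectral measures of $H$ and $H^\flat$ at $\Omega$ have the same moments up to order $2n_1=30D$. They therefore give $\Pi$ the same integral. The measure of $H^\flat$ is supported in $[0,7]$, so the measure $\mu_H$ of $H$ satisfies
$$
\int_{E>8}E^D\,\mu_H(dE)\le8^{-29D}7^{30D}\le e^{-D}.
$$
The claim follows. The same argument applies to the model. ∎

#### 7.3.2 Proof of Lemma 7.2

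By symmetry consider the first operator, in a fixed degree. Write its squared norm on level $\ell$ as $1-\zeta_\ell^2$ with $\zeta_\ell\ge0$, and put $\zeta_{-1}=\zeta_{-2}=1$. We claim that
$$
\zeta_\ell\ge q\zeta_{\ell-2}-C\eta_\ell. \tag{7.3}
$$
If the operator is zero this is clear. Otherwise, let $v$ be a unit vector attaining the norm. Then $v=\hat B\hat B^*v$, and by (3.3)
$$
\zeta_\ell^2=\|\hat A\hat B^*v\|^2+\|\hat B\hat A^*\hat B^*v\|^2 .
$$
By (3.4), the pair $(\hat A\hat B^*v,\hat B\hat A^*\hat B^*v)$ equals $-q(\hat B^*\hat Av,\hat A^*v)+O(\eta_\ell)$. Using (3.3) again,
$$
\|\hat B^*\hat Av\|^2+\|\hat A^*v\|^2=1-\|\hat B\hat Av\|^2=1-\|(\hat B\hat A\hat B)\hat B^*v\|^2\ge\zeta_{\ell-2}^2 .
$$
The last step holds because $\hat B\hat A\hat B$ is here the adjoint of our operator on level $\ell-2$. This proves (7.3).

Iterating with $n=\lfloor\ell/2\rfloor$ gives $\zeta_\ell\ge q^{n+1}-C\eta_\ell r_{n+1}^2/\lambda$. Hence $1-\zeta_\ell^2\le r_{n+1}^2(1+C\eta_\ell/\lambda)$, as claimed. ∎

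#### 7.3.3 Proof of Lemma 7.3

We work on level $2n$ and degree $k$. Put $y=q^n$, $\eta=\eta_{2n}$, $P'=1-P$, $R'=1-R$, and $Wv=(\hat A\hat B^*v,\hat B\hat A^*v)$. Since $P',R'$ are projections with sum $1-S$,
$$
P'R'+R'P'=-S(1-S),\qquad P'R'P'+R'P'R'=S^2(1-S). \tag{7.4}
$$

**Step 1.** We show that
$$
SY=qYS+O(\eta),\qquad WS=O(\eta),\qquad Y^*Y=(1-S)(1+qS)-W^*W+O(\eta). \tag{7.5}
$$
By (3.3),
$$
SY=\hat A^*(\hat A\hat B^*)\hat A^*+\hat B^*(\hat B\hat A^*)\hat B^*,\qquad YS=-\hat A^*\hat B^*R'-\hat B^*\hat A^*P'.
$$
Now (3.4) gives the first identity.

Next, $\hat A\hat B^*S=-\hat A\hat B^*\hat A\hat A^*=O(\eta)$, by (3.4) and $\hat A^2=0$. The other component of $W$ is symmetric.

For the third identity, (3.3) gives
$$
\|\hat A^*\hat B^*v\|^2+\|\hat B^*\hat A^*v\|^2=\langle v,(1-S)v\rangle-\|Wv\|^2 .
$$
By (3.4), the cross term in $\|Yv\|^2$ is
$$
2\operatorname{Re}\langle\hat B\hat A^*\hat B^*v,\hat A^*v\rangle=-q\langle v,(P'R'+R'P')v\rangle+O(\eta)\|v\|^2 .
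$$
Conclude with (7.4).

**Step 2.** With $s_\pm=\max(\pm s,0)$, define
$$
\varphi(s)=(1-s)(1+qs)-q^2(1+s_-)(y^2-s^2)_+ .
$$
We show that
$$
Y^*Y\le\varphi(S)+C\lambda^2\mathsf x_n^2. \tag{7.6}
$$
If $n=0$ then $S=-1$, and if $y<\lambda$ then the subtracted term in $\varphi$ is at most $2\lambda^2$. In both cases (7.6) follows from (7.5) and (7.1). So let $\lambda\le y\le q$.

Lemma 7.2 and (3.3) give
$$
\|\hat A\hat B^*v\|^2+\|\hat B\hat A^*\hat B^*v\|^2\ge\big(q^2y^2-Cr_{n+1}^2\eta/\lambda\big)\|P'v\|^2 .
$$
By (3.4), the second term on the left is $q^2\|R'P'v\|^2+O(\eta)\|v\|^2$. Add the symmetric inequality and use (7.4) to get
$$
W^*W\ge q^2(1-S)(y^2-S^2)-Cr_{n+1}^2\eta/\lambda. \tag{7.7}
$$
Put $g(s)=\mathbf 1_{|s|<y}(1-s_+)^{-1/2}$. Then $g^2\le C/r_{n+1}^2$ and $|1-g(s)|\le C|s|/\lambda$. Since $WS=O(\eta)$, the latter bound implies $Wg(S)=W+O(\eta/\lambda)$. Multiplying (7.7) by $g(S)$ on both sides therefore gives
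$$
W^*W\ge q^2(1+S_-)(y^2-S^2)_+-C\eta/\lambda .
$$
Together with (7.5) and (7.1), this proves (7.6).

**Step 3.** Put $\Delta(s)=(2+\kappa+\lambda s)(2+\kappa+\lambda qs)$, and note that $\varphi(-y)=\mathsf x_n^2$. We show that
$$
\sup_{|s|\le1}\frac{\varphi(s)}{\Delta(s)}\le(1+C\lambda^2)\frac{\mathsf x_n^2}{\Delta(-y)}. \tag{7.8}
$$
For $|s|\le y$, direct expansion gives
$$
\varphi(-y)-\varphi(s)=(y+s)\big[(1-q)(1-q(y-s))+q^2s_-(y-s)\big].
$$
The bracket is nonnegative if $q(y-s)\le1$. Otherwise $s<0$, its first term is at least $-(1-q)q|s|$, and its second term is at least $q|s|$. So it is nonnegative in all cases. As $\varphi$ decreases on $[y,1]$ and $\Delta$ increases, (7.8) holds for $s\ge-y$.

For $s=-u$ with $u\ge y$, the logarithmic derivative of $\varphi/\Delta$ in $u$ is at most
$$
\frac{1-q-2qu}{(1+u)(1-qu)}+\frac{2\lambda}{2-\lambda}.
$$
This is negative for $u\ge3\lambda$ and at most $C\lambda$ for $u\le3\lambda$. This proves (7.8).

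**Step 4.** Let $\tilde X=(K+\kappa)^{-1/2}X(K+\kappa)^{-1/2}$. By (7.2), replacing $K$ with $2+\lambda S$ changes the norms of its blocks by a factor $1+O(\lambda^2)$. Expanding in powers of $S$ and using (7.5),
$$
(2+\kappa+\lambda S)^{-1/2}Y=Y(2+\kappa+\lambda qS)^{-1/2}+O(\eta).
$$
Put $\mathsf d_n'=\mathsf d_n+\kappa-C_0\lambda^2$. For $C_0$ large, (7.1), (7.6) and (7.8) now give, on level $2n$,
$$
\|\tilde X\|\le\frac{\mathsf x_n}{\sqrt{\mathsf d_n'\mathsf d_{n+1}'}},\qquad \|(K+\kappa)^{-1}\|\le\frac{1+C\lambda}{\mathsf d_n'} .
$$
Consider the Neumann series
$$
(H^\flat+\kappa)^{-1}=(K+\kappa)^{-1/2}\sum_{i\ge0}(-\tilde X-\tilde X^*)^i(K+\kappa)^{-1/2}.
$$
Its blocks are majorized, term by term, by $1+C\lambda$ times the corresponding series for $(\mathsf J+\kappa-C_0\lambda^2)^{-1}$. That series has nonnegative terms, and it converges because $\mathsf J\ge0$ and $\kappa>C_0\lambda^2$.

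This proves the lemma for $G$. By (5.3), the model satisfies (7.2), (7.6) and the first identity in (7.5), so the same argument applies to $G^\circ$. ∎

#### 7.3.4 Proof of Lemma 7.4

Define vectors in $\mathcal H$ by
$$
\mathsf f_0=\hat B^*\Omega,\qquad \mathsf u_m=\hat A^*\mathsf f_{m-1},\qquad \mathsf f_m=\hat B^*\mathsf u_m/r_m,
$$
and define $\mathsf f_m',\mathsf u_m'$ by exchanging $\hat A$ and $\hat B$. Let $\iota$ send $\Omega,f_m,f_m',u_m,u_m'$ to $\Omega,\mathsf f_m,\mathsf f_m',\mathsf u_m,\mathsf u_m'$. By Lemma 7.2 and (7.1), $\|\mathsf f_m\|\le\prod_{i\le m}(1+Ci/p)\le2$, and likewise for $\mathsf f_m'$.

Consider the errors
$$
z_m=\hat A\mathsf f_m,\qquad \tilde z_m=\hat B\hat A^*\mathsf f_m+q^{m+1}\mathsf f_m' .
$$
By (3.3) and (3.4), both are $O(\eta_0)$ for $m=0$, and for $m\ge1$
$$
r_mz_m=q\hat B^*\hat A^*z_{m-1}+O(\eta_{2m}),\qquad r_m\tilde z_m=q\hat A^*\hat B^*\tilde z_{m-1}+O(\eta_{2m}).
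$$
By (3.4), $z_{m-1}$ is within $O(\eta_{2m})$ of the range of $\hat B^*$, and $\tilde z_{m-1}$ is within $O(\eta_{2m})$ of the range of $\hat A^*$. So Lemma 7.2 applies to both recursions. For $\epsilon_m=\|z_m\|+\|\tilde z_m\|$ it gives
$$
\epsilon_m\le q(1+Cm/p)\epsilon_{m-1}+C\eta_{2m}/r_m .
$$
Since $\sum_{i=1}^mq^{m-i}/r_i\le Cr_m/\lambda$, we obtain $\epsilon_{m-1}\le Cr_m\,m/p$. The primed errors obey the same bound.

Now (3.3) gives
$$
\hat A\mathsf u_m=\mathsf f_{m-1}-\hat A^*z_{m-1},\qquad \hat B\mathsf u_m=-q^m\mathsf f'_{m-1}+\tilde z_{m-1},\qquad \hat B\mathsf f_m=\frac{\mathsf u_m+q^m\mathsf u_m'-\hat B^*\tilde z_{m-1}}{r_m}.
$$
Apart from these three relations and their mirror images, all the defining relations of the model hold exactly in $\mathcal H$.

Level $2m$ of the model has the orthonormal basis $u_m'$, $(u_m+q^mu_m')/r_m$. The third relation shows that $\iota$ is bounded on this basis. The coefficients of the basis are at most $1/r_m$, so on level $\ell$ each operator of the model is intertwined by $\iota$ up to $O((\ell+1)/p)$.

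By Corollary 3.2 and (3.2), the same is true of $D_+$, $D_-$ and their adjoints, with $Q$ and $Q^*$ acting on $\mathcal H$. Composing two of these operators proves the lemma. ∎

## 8 Asymptotics of the $q$-Pochhammer weight: proof of Lemma 5.2

We use two cases of the modular transformation of theta functions [20, §20.7], both of which follow from Poisson summation:
$$
\sum_{n\ge0}(-1)^nq^{(n+\frac12)^2}\sin((2n+1)\theta)=\sqrt{\tfrac\pi\lambda}\,e^{-\theta^2/\lambda}\sum_{n\ge0}(-1)^ne^{-\pi^2(n+\frac12)^2/\lambda}\sinh\tfrac{(2n+1)\pi\theta}\lambda,
$$
$$
\sum_{n\in\mathbb Z}(-1)^nq^{(n+j)^2}=2\sqrt{\tfrac\pi\lambda}\sum_{n\ge0}e^{-\pi^2(n+\frac12)^2/\lambda}\cos((2n+1)\pi j).
$$
By the second identity, the atom in Lemma 5.1 has mass $\mathfrak m(\mathbf 1_{|j|<1/2}\cos\pi j+o(1))$.

On the right side of the first identity, for $0<\theta\le\pi/2$, the ratio of term $n$ to term $0$ is at most $(2n+1)e^{-\pi^2n^2/\lambda}$ in absolute value. Hence, by (5.2), uniformly for $0<z\le\pi/2\lambda$,
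$$
\rho(\lambda z)=(1+o(1))\,\frac{\mathfrak m}\pi\,\sin(\lambda z)\,e^{-\lambda z^2}\sinh(\pi z). \tag{8.1}
$$

Let $x=\frac12\pm j$ converge to $x_\infty$. The range $\theta>\pi/2$ contributes at most $C(\kappa/2)^M=o(\mathfrak m)$ to $\int F_\tau\,d\nu_x$. On the remaining range put $\theta=\lambda z$. Since $E_x(\lambda z)/\lambda^2\to x_\infty^2+z^2$, formula (8.1) shows that the integrand of $\mathfrak m^{-1}\int F_\tau\,d\nu_x$ converges pointwise to
$$
e^{-\tau(x_\infty^2+z^2)}\,\frac{z\sinh(\pi z)}{\pi(x_\infty^2+z^2)}. \tag{8.2}
$$

Since $E_x(\theta)\ge\theta^2/2$ on $[0,\pi/2]$, the integrand is at most
$$
C\,\frac{\sinh\pi z}z\Big(1+\frac{\tau z^2}{2M}\Big)^{-M}.
$$
The function $z\mapsto\frac Mz\log(1+\frac{\tau z^2}{2M})$ first increases and then decreases. For large $M$ it exceeds $5$ both at $z=12/\tau$ and at $z=2M$, and hence also in between. So the integrand is at most $Ce^{-z}$, and dominated convergence applies.

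The substitution $E=x_\infty^2+z^2$ turns the integral of (8.2) into
$$
\int_{x_\infty^2}^\infty e^{-\tau E}\,\frac{\sinh\big(\pi\sqrt{E-x_\infty^2}\big)}{2\pi E}\,dE .
$$
Adding the two values of $x_\infty$ and the atom proves the lemma. ∎
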